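\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\El}{\mathcal{L}}
\newcommand{\Ht}{\mathcal{H}}
\newcommand{\dist}{\mathsf{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks[3]

\title{Nonlinear stability and mobility of the Ginzburg-Landau vortex under nonlocalized perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the degree-one vortex of the parabolic Ginzburg-Landau equation in the plane is nonlinearly stable, uniformly in time, against small bounded perturbations and arbitrary phase modulations with small bounded gradient. No symmetry, decay or finiteness of the renormalized energy is assumed, and the phase may grow linearly in space. In a nearly uniform background current $k_0$, we show that the vortex obeys the mobility law $\dot a \approx -2k_0^\perp/\log(1/|k_0|)$ on time averages for all times. For bounded perturbations we obtain orbital stability in $L^\infty$ and convergence to a modulated vortex at rate $t^{-1/2}$. The main obstacle is that the current generated by a moving vortex is not controlled by its Duhamel formula on long time intervals. We overcome it by deriving a force balance from a Liouville theorem for the linearized flow. This balance shows that the vortex absorbs the ambient current, which then obeys a maximum principle.
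\end{abstract}

\section{Introduction}

One of the simplest evolution laws that carry topological point defects is the parabolic Ginzburg-Landau equation
\begin{equation}\label{GL}
\partial_t u = \Delta u + (1-|u|^2)u, \qquad x \in \R^2,\ t \geq 0,\ u \in \C.
\end{equation}
As an amplitude equation it describes stripes in anisotropic media, with the zeros of $u$ marking dislocations. It also models relaxation in superconductors and liquid crystals~\cite{AK}. We call $\nabla \arg u$ the \emph{current}. The elementary defect is the \emph{vortex}, the stationary solution $V(x) = f(|x|)\re^{\ri\theta}$, where $\theta$ is the polar angle and $f$ increases from $f(0)=0$ to $f(\infty)=1$.

Vortices are commonly treated as particles that move in response to the surrounding current, which presupposes that they are stable. Proving this is delicate. The vortex has infinite energy, the continuous spectrum of the linearization reaches the origin, and the three zero modes generated by symmetry are not square integrable. Weinstein and Xin~\cite{WX} proved nonlinear asymptotic stability against small localized \emph{co-rotational} perturbations, see also~\cite{GU,PP}, and linear $L^2$-stability without symmetry. Gravejat, Pacherie and Smets~\cite{GPS} removed the symmetry assumption at the level of the energy. They showed that the renormalized energy is coercive near the orbit of $V$, and deduced orbital stability for the Gross-Pitaevskii flow. Their framework requires the perturbation of the current to be square integrable. The nonlinear asymptotic stability of vortices is described in~\cite{PP} as widely open in general.

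Localization excludes the situation for which the particle picture was developed, namely a vortex driven by a background current. Matched asymptotics~\cite{BPK,NEU,PIR} predict that a vortex in a small uniform current $k_0$ moves at a right angle to $k_0$, with a speed $c$ given to leading order by
\begin{equation}\label{law}
c\log(1/c) = 2|k_0|.
\end{equation}
Laws of this type have been justified in the singular limit of vanishing core size~\cite{LIN,JS,BOS,KS}, also with applied currents~\cite{TI,ST}, and the limit has been studied for infinite-energy data~\cite{CC}. These results concern time intervals whose length is tied to the small parameter. We know of no result which shows that a vortex survives for all time in a fixed nondecaying current. For patterns without defects, stability against bounded nonlocalized perturbations was proved in~\cite{HRS,DR}.

In this paper we prove that the vortex is stable for all time in every sufficiently small bounded current, and we justify~\eqref{law} globally in time.

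\subsection{Statement of main results}

For $u_0 \in L^\infty(\R^2)$, equation~\eqref{GL} has a unique bounded solution $u$, which is global and smooth for $t>0$. We consider data
\begin{equation}\label{data}
u_0 = \re^{\ri\gamma_0}(V + w_0), \qquad E_0 := \|\nabla\gamma_0\|_\infty + \|w_0\|_\infty,
\end{equation}
with $\gamma_0 \colon \R^2 \to \R$ Lipschitz and $w_0 \colon \R^2 \to \C$ bounded. The phase $\gamma_0$ need not be bounded, and $\nabla\gamma_0$ need not have any asymptotic structure.

\begin{theorem}\label{t:main}
There exist $\epsilon, M > 0$ such that the following holds whenever $0 < E_0 < \epsilon$. For each $t \geq 1$ the solution $u(t)$ has exactly one zero $a(t)$, which is nondegenerate and depends smoothly on $t$. There is a smooth real function $\gamma(x,t)$ such that
\begin{equation}\label{e:main1}
\big\|u(t) - \re^{\ri\gamma(t)}V(\cdot - a(t))\big\|_\infty + \|\nabla\gamma(t)\|_\infty + |\dot a(t)| \leq ME_0
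\end{equation}
for all $t \geq 1$. Moreover, for all $t \geq s \geq 1$,
\begin{equation}\label{e:main2}
|a(t) - a(s)| \leq \frac{ME_0}{\log(1/E_0)}\big(t - s + E_0^{-2}\big).
\end{equation}
\end{theorem}

If the initial current is nearly uniform, we can identify the velocity. We write $x^\perp = (-x_2,x_1)$.

\begin{theorem}\label{t:mobility}
For every $\delta > 0$ there exists $\epsilon > 0$ such that, whenever $k_0 \in \R^2$ and the data~\eqref{data} satisfy
\[
0 < |k_0| < \epsilon, \qquad \|\nabla\gamma_0 - k_0\|_\infty \leq \epsilon|k_0|, \qquad \|w_0\|_\infty \leq |k_0|,
\]
we have, for all $t \geq s \geq 1$,
\[
\left|a(t) - a(s) + \frac{2k_0^\perp}{\log(1/|k_0|)}(t-s)\right| \leq \frac{\delta|k_0|}{\log(1/|k_0|)}\big(t - s + |k_0|^{-2}\big).
\]
\end{theorem}

Thus~\eqref{law} holds for the mean velocity on every time interval of length at least $|k_0|^{-2}$, however late. Our last result gives orbital stability in $L^\infty(\R^2)$, with decay.

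\begin{theorem}\label{t:decay}
There exist $\epsilon, M > 0$ such that, if $\gamma_0 = 0$ and $0 < E_0 = \|w_0\|_\infty < \epsilon$, the functions $a$ and $\gamma$ of Theorem~\ref{t:main} satisfy, for all $t \geq 1$,
\begin{gather*}
\|u(t) - V(\cdot - a(t))\|_\infty \leq ME_0, \qquad |a(t)| \leq \frac{ME_0\sqrt t}{\log(1+t)},\\
\big\|u(t) - \re^{\ri\gamma(t)}V(\cdot - a(t))\big\|_\infty + \|\nabla\gamma(t)\|_\infty + |\dot a(t)| \leq \frac{ME_0}{\sqrt t}.
\end{gather*}
\end{theorem}

\subsection{Strategy of proof}

We write $u = \re^{\ri\gamma}(V(\cdot - a) + w)$ and estimate $\nabla\gamma$ and $w$ in $L^\infty$. The use of a phase modulation together with $L^\infty$-estimates, in which decay comes from the smoothing of the heat semigroup, is taken from~\cite{HRS,DR}.

The new difficulty is the motion of the zero. It enters the equation for the current as a point source $-2\pi\dot a^\perp\delta_{a(t)}$. The planar heat kernel has height $1/(4\pi t)$, so the Duhamel integral of this source is bounded only by $\sup|\dot a|\log t$. We therefore have to use the sign of the source, and do so in three steps.

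First, a Liouville theorem for the linearized flow shows that $\dot a$ and the deviation from $V$ near the core are much smaller than the global size $\eta$ of the perturbation. The scheme of combining a blow-up argument with a Liouville theorem is familiar from inner-outer gluing~\cite{DPW}.

Second, we split $\nabla\gamma$, up to small errors, into a field $-P$ induced by the recent motion of the vortex and an \emph{ambient current} $K$, whose source is spread over the length $1/\eta$. Smallness of $\nabla\gamma$ at the core then becomes a force balance: a logarithmic time average of $\dot a^\perp$ is approximately a positive multiple of $K(a)$. Hence the source is a damping term for $K$.

Third, we apply the maximum principle to $|K|^2$. Far from the core, $K$ solves a quasilinear parabolic equation up to errors that are concentrated along the past trajectory of the vortex. The quadratic gradient terms in this equation are absorbed by the convexity of $|K|^2$, as in Bernstein's method; in~\cite{DR} a quadratic gradient term is removed by the Cole-Hopf transform instead. An explicit barrier moves the remaining errors to the current position of the vortex, where the damping dominates them.

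\subsection{Outline}

In~\S\ref{sec:prelim} we collect known facts on the vortex and introduce modulated variables. The linear analysis is contained in~\S\ref{sec:linear}. In~\S\ref{sec:scheme} we derive the force balance and the differential inequality for $K$, and in~\S\ref{sec:proofs} we prove the three theorems. Open problems are discussed in~\S\ref{sec:discussion}. Appendix~\ref{app:A} contains an interior estimate and Appendix~\ref{app:B} the local theory.

\paragraph*{Notation.} We set $\langle z,z'\rangle = \Re(z\overline{z'})$ and $Q_R = B_R(0) \times [-R^2,0]$. The relation $X \lesssim Y$ means $X \leq CY$ with an absolute constant $C$. We fix smooth radial functions $\chi$ and $\varphi$ that vanish outside $B_1(0)$, with $0 \leq \chi \leq 1$, $\chi = 1$ on $B_{1/2}(0)$, $\varphi > 0$ in $B_1(0)$ and $\int\varphi = 1$. We put $\chi^\ell = \chi(\cdot/\ell)$ and $\varphi^\ell = \ell^{-2}\varphi(\cdot/\ell)$. Given a curve $a(t)$, we write $r = |x - a(t)|$ and $h_a(x,t) = h(x - a(t))$. Finally, $\Ht[X](t) = \int_0^t \re^{(t-s)\Delta}X(s)\de s$.

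\section{Preliminaries}\label{sec:prelim}

The linearization of~\eqref{GL} about $V$ is the real-linear symmetric operator
\[
\El z = \Delta z + (1-f^2)z - 2\langle V,z\rangle V.
\]
We use the following published facts.
\begin{itemize}
\item[(V1)] $V$ is smooth with bounded derivatives, $f'(0) > 0$, $0 < f < 1$ on $(0,\infty)$, and $1 - f(s) + s|f'(s)| \lesssim s^{-2}$ for $s \geq 1$~\cite{CEQ,HH}. By the profile equation, also $|f''(s)| \lesssim s^{-2}$, so that $|\nabla^jV| \lesssim (1+|x|)^{-j}$ for $j \leq 2$.
\item[(V2)] $\int\langle\El z,z\rangle \leq 0$ for all $z \in C_c^\infty(\R^2,\C)$~\cite{MIR,DFK}.
\item[(V3)] Every bounded solution of $\El z = 0$ lies in $\mathcal Z := \mathrm{span}_\R\{\ri V,\partial_1V,\partial_2V\}$~\cite[Theorem~3.2]{PR}.
\end{itemize}

We measure the distance to the family of modulated vortices by
\[
\dist(u) = \inf\big\{\|\nabla\gamma\|_\infty + \|w\|_\infty : u = \re^{\ri\gamma}(V(\cdot - a) + w),\ a \in \R^2\big\}.
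\]
Suppose that $u(t)$ has a single zero $a(t)$ and that $u\overline{V_a}$ has a smooth argument $\tilde\gamma$ on $\{r \geq \frac12\}$. We then choose the particular decomposition
\begin{equation}\label{coords}
\gamma = (1-\chi_a)\tilde\gamma + \chi_a\,\tilde\gamma\big(a(t) + (1,0),t\big), \qquad w = \re^{-\ri\gamma}u - V_a.
\end{equation}
With $\rho = |u|$ we have $u = \rho\re^{\ri(\theta_a + \gamma)}$ and $w = (\rho - f_a)\re^{\ri\theta_a}$ for $r \geq 1$. The deviation near the core is measured by
\[
\mathcal C_R(t) = |\dot a(t)| + \|(\nabla\gamma,\partial_t\gamma,w)(t)\|_{C^1(B_R(a(t)))}, \qquad R \geq 2.
\]
The following result is proved in Appendix~\ref{app:B}.

\begin{proposition}\label{p:local}
For $S \geq 1$ there are $\epsilon_S, C_S > 0$ with the following property. Let $u$ solve~\eqref{GL} with $u(t_0) = \re^{\ri\gamma_0}(V(\cdot - a_0) + w_0)$ and $E := \|\nabla\gamma_0\|_\infty + \|w_0\|_\infty \leq \epsilon_S$.
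\begin{itemize}
\item[(i)] For $t \in [t_0,t_0+S]$ we have $\|u(t) - \re^{\ri\gamma_0}V(\cdot - a_0)\|_\infty \leq C_SE$.
\item[(ii)] For $t \in [t_0+1,t_0+S]$ the function $u(t)$ has exactly one zero $a(t)$, which is nondegenerate. The functions $a$, $\gamma$ and $w$ are well defined and smooth and, for a suitable branch of the argument,
\[
|a(t) - a_0| + |\dot a(t)| + \|\gamma(t) - \gamma_0\|_\infty + \|(\nabla\gamma,\partial_t\gamma,w,\partial_tu)(t)\|_{C^3} \leq C_SE.
\]
\item[(iii)] For such $t$ and all $\alpha \in \R$, $R \geq 2$, the quantity $\mathcal C_R(t)$ is at most a constant, depending only on $R$, times the $C^2$-norm of $u - \re^{\ri\alpha}V(\cdot - a(t))$ on $B_R(a(t)) \times [t-\frac12,t]$.
\end{itemize}
\end{proposition}

\section{Linear analysis}\label{sec:linear}

\subsection{A Liouville theorem}

The next result expresses that a vortex can neither move steadily nor rest in a nonzero current at the linear level, as long as the current stays bounded.

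\begin{proposition}\label{p:liouville}
Let $z$ be a smooth solution of $\partial_tz = \El z$ on $\R^2 \times (-\infty,0]$ such that $\partial_tz$ is bounded. Suppose $z(\cdot,0) = V(\sigma + \ri\psi)$ for $|x| \geq 1$, where $\sigma,\psi$ are real and $\sigma,\nabla\sigma,\nabla\psi$ are bounded. Then $z$ is independent of $t$ and belongs to $\mathcal Z$.
\end{proposition}

\begin{proof}
We begin with a reverse Poincar\'e inequality, as in~\cite{CM}. Let $y$ be any smooth solution and $R \geq 1$. The usual energy estimate gives $\int_{Q_{2R}}|\nabla y|^2 \lesssim \int_{Q_{3R}}|y|^2$. Let $\zeta$ be a parabolic cutoff between $Q_R$ and $Q_{2R}$. Then $q := (\partial_t - \El)(\zeta y)$ satisfies $|q| \lesssim R^{-1}(|y| + |\nabla y|)$. Testing with $\partial_t(\zeta y)$ and using (V2) at $t = 0$ gives $\int|\partial_t(\zeta y)|^2 \leq \int|q|^2$. Hence
\[
\int_{Q_R}|\partial_ty|^2 \lesssim R^{-2}\int_{Q_{3R}}|y|^2.
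\]
Applying this to $\partial_tz$, $\partial_t^2z$ and $\partial_t^3z$, we get $\int_{Q_R}|\partial_t^4z|^2 = O(R^{-2})$. So $\partial_tz$ is a bounded polynomial in $t$. Therefore $z = z_0 + tz_1$ with $\El z_1 = 0$ and $\El z_0 = z_1$. By (V3), $z_1 = c_0\ri V + c\cdot\nabla V$.

For $Y \in \mathcal Z$, integration by parts gives
\begin{equation}\label{green}
\int\chi^R\langle z_1,Y\rangle = \int\big\langle z_0,(\Delta\chi^R)Y + 2\nabla\chi^R\cdot\nabla Y\big\rangle.
\end{equation}
Note that $z_0 = O(1+|x|)$. For $Y = \ri V$ the left-hand side is $c_0\int\chi^Rf^2$ and the right-hand side is $O(R)$, so $c_0 = 0$. For $Y = \partial_jV$ the left-hand side is $\pi c_j\log R + O(1)$ and the right-hand side is $O(1)$, so $c = 0$. Thus $z = z_0$ and $\El z_0 = 0$. By (V3) it remains to show that $z_0$ is bounded.

For $|x| \geq 1$, the real part of $V^{-1}\El z_0 = 0$ reads
\[
\Delta\sigma + 2\nabla\log f\cdot\nabla\sigma - 2\nabla\theta\cdot\nabla\psi - 2f^2\sigma = 0.
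\]
So $(\Delta - 2)\sigma = O(|x|^{-1})$, and comparison with a multiple of $|x|^{-1}$ yields $\sigma = O(|x|^{-1})$. The field $J = \langle\ri V,\nabla z_0\rangle + \langle\ri z_0,\nabla V\rangle$ is divergence free on $\R^2$, because $\El z_0 = \El(\ri V) = 0$. It equals $f^2(\nabla\psi + 2\sigma\nabla\theta)$ for $|x| \geq 1$. Extending $\psi$ smoothly to $\R^2$, we obtain
\[
\Delta\psi = \dv(\nabla\psi - J), \qquad \nabla\psi - J = O\big((1+|x|)^{-2}\big).
\]
The convolution of $\nabla\psi - J$ with the gradient of the fundamental solution is bounded. It differs from $\psi$ by a harmonic function of at most linear growth. Hence $z_0 = \ri V\,k\cdot x + O(1)$ for some $k \in \R^2$. Inserting this and $Y = \partial_jV$ into~\eqref{green} and using (V1), we find
\begin{align*}
0 &= \int k\cdot x\,\big(\Delta\chi^R\,\partial_j\theta + 2\nabla\chi^R\cdot\nabla\partial_j\theta\big) + O(R^{-1})\\
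&= \pi k_j^\perp\int_0^\infty\big(s\chi''(s) - \chi'(s)\big)\de s + O(R^{-1}) = 2\pi k_j^\perp + O(R^{-1}).
\end{align*}
So $k = 0$, and $z_0$ is bounded.
\end{proof}

\subsection{Kernel estimates}

We regularize the current of the vortex by setting $b = \varphi * (x^\perp/|x|^2)$. Then $b = \nabla\theta$ for $|x| \geq 1$, $\dv b = 0$ and $\curl b = 2\pi\varphi$. Let $\Sigma$ be the symmetric part of $\nabla b$. For every constant vector $c$ we have
\begin{equation}\label{ident}
\nabla(c\cdot b) = \Sigma c - \pi\varphi\,c^\perp = (c\cdot\nabla)b - 2\pi\varphi\,c^\perp.
\end{equation}
We write $\|h\|_* = \|h\|_{L^{3/2}} + \|h\|_\infty$.

\begin{lemma}\label{l:kernel}
For $\tau > 0$, $z \in \R^2$, $\ell \geq 1$ and $j \leq 2$, it holds
\begin{gather}
|\nabla^j\re^{\tau\Delta}b(z)| \lesssim (1+|z|+\sqrt\tau)^{-1-j},\label{K1}\\
\Big|\re^{\tau\Delta}\varphi(z) - \frac1{4\pi(1+\tau)}\Big| \lesssim \frac{1+|z|}{(1+\tau)^{3/2}}, \qquad \|\re^{\tau\Delta}(\varphi - \varphi^\ell)\|_\infty \lesssim \ell\tau^{-3/2},\label{K2}\\
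\|\re^{\tau\Delta}h\|_\infty + \sqrt\tau\,\|\nabla\re^{\tau\Delta}h\|_\infty \lesssim (1+\tau)^{-2/3}\|h\|_*.\label{K3}
\end{gather}
Moreover, let $0 < t \leq T_*$ and let a curve satisfy $|z(\tau) - z(0)| \leq C_0\tau/\sqrt{T_*}$ on $[0,t]$. Then
\begin{equation}\label{K4}
\int_0^t\big|\re^{\tau\Delta}\Sigma(z(\tau))\big|\de\tau \leq C(C_0).
\end{equation}
\end{lemma}

\begin{proof}
Estimate~\eqref{K1} follows from $\re^{\tau\Delta}b = \varphi * \big((1 - \re^{-|x|^2/4\tau})x^\perp/|x|^2\big)$. Estimates~\eqref{K2} and~\eqref{K3} are immediate from the form of the heat kernel. Since $\re^{\tau\Delta}b$ is a radial function times $z^\perp$, its gradient at the origin is antisymmetric. So $\re^{\tau\Delta}\Sigma(0) = 0$, and~\eqref{K1} gives $|\re^{\tau\Delta}\Sigma(z)| \lesssim |z|(1+|z|+\sqrt\tau)^{-3}$. As $|z(\tau) - z(0)| \leq C_0\sqrt\tau$, the integrand in~\eqref{K4} is at most a constant times
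\[
|z(0)|\big(|z(0)| + \sqrt\tau\big)^{-3} + (T_*\tau)^{-1/2},
\]
which has a bounded integral over $[0,T_*]$.
\end{proof}

\section{Nonlinear iteration scheme}\label{sec:scheme}

From now on we translate time so that the initial datum is prescribed at $t = -1$. Let $\mu \in \{0,\frac12\}$, $T \geq 0$ and $0 < E_0 \leq \eta$, with $\eta$ small. Throughout this section, $u$ is a solution satisfying
\begin{equation}\label{boot}
\dist(u(-1)) \leq E_0, \qquad \dist(u(t)) \leq \omega(t) := \eta(2+t)^{-\mu} \quad \text{for } -1 \leq t \leq T.
\end{equation}
All constants are independent of $u$, $T$, $E_0$ and $\eta$. When we say that an inequality involving $\delta$ and $C_\delta$ holds \emph{for every} $\delta$, we mean that for each $\delta > 0$ there are $C_\delta,\eta_\delta > 0$ such that it holds whenever $\eta \leq \eta_\delta$.

By Proposition~\ref{p:local}, the variables~\eqref{coords} are defined for $0 \leq t \leq T$, with $\gamma$ chosen continuous in $t$, and
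\begin{equation}\label{basic}
|\dot a(t)| + \|(\nabla\gamma,\partial_t\gamma,w)(t)\|_{C^3} \lesssim \omega(t).
\end{equation}
At $t = 0$ the right-hand side can be replaced by $E_0$.

\subsection{The core}

\begin{proposition}\label{p:core}
Fix $R \geq 2$. For every $\delta$ we have $\mathcal C_R(t) \leq \delta\omega(t) + C_\delta E_0\re^{-t}$ on $[0,T]$, where $C_\delta$ and $\eta_\delta$ may depend on $R$.
\end{proposition}

\begin{proof}
We claim that there are $S \geq 1$ and $\nu_0 > 0$ such that any solution with $\dist(u) \leq \nu \leq \nu_0$ on $[t-S,t]$ satisfies $\mathcal C_R(t) \leq \delta\nu/2$. The proposition follows from the claim, with $\nu = 2\omega(t)$, if $t \geq 2S$, and from Proposition~\ref{p:local}(ii) if $t \leq 2S$.

If the claim fails, there are solutions $u_n$ with $\dist(u_n) \leq \nu_n \to 0$ on $[-n,0]$ and $\mathcal C_R(0) > \delta\nu_n/2$. By symmetry we may assume $a_n(0) = 0$ and $\gamma_n(0,0) = 0$. Put $z_n = (u_n - V)/\nu_n$. By Proposition~\ref{p:local}(ii), we have $|\partial_tz_n| \lesssim 1$ and $|z_n| \lesssim 1 + |x| + |t|$ for $1-n \leq t \leq 0$. By parabolic regularity, a subsequence converges in $C^\infty_{\mathrm{loc}}(\R^2 \times (-\infty,0])$ to a solution $z$ of $\partial_tz = \El z$ with $\partial_tz$ bounded.

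For $|x| \geq 1$ we have $u_n(0) = V(\rho_n/f)\re^{\ri\gamma_n}$. The functions $(\rho_n/f - 1)/\nu_n$ and $\nabla\gamma_n/\nu_n$ are uniformly bounded in $C^2$ there. Hence $z$ satisfies the hypotheses of Proposition~\ref{p:liouville}, and $z = c_0\ri V + c\cdot\nabla V$. Since $z(0,0) = 0$ and $\nabla V(0)$ is invertible, $c = 0$. Thus $u_n = \re^{\ri c_0\nu_n}V + o(\nu_n)$ in $C^2_{\mathrm{loc}}$. Proposition~\ref{p:local}(iii) now gives $\mathcal C_R(0) = o(\nu_n)$, a contradiction.
\end{proof}

\subsection{The phase equation}

Let $k = b_a + \nabla\gamma$. For $r \geq 1$ this is the current $\nabla\phi$ of $u = \rho\re^{\ri\phi}$, and~\eqref{GL} becomes
\begin{equation}\label{polar}
\partial_t\rho = \Delta\rho + \rho(1 - \rho^2 - |k|^2), \qquad \partial_t\phi = \Delta\phi + 2k\cdot\nabla\log\rho.
\end{equation}
We define $F$ on all of $\R^2 \times [0,T]$ by
\begin{equation}\label{phase}
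(\partial_t - \Delta)\gamma = \dot a\cdot b_a + F.
\end{equation}
Then $F = 2k\cdot\nabla\log\rho$ for $r \geq 1$.

\begin{lemma}\label{l:forcing}
We have
\begin{equation}\label{Fbound}
|F| \lesssim \omega(1+r)^{-2} + \omega^3 + E_0\re^{-t}\big((1+r)^{-1} + \omega\big).
\end{equation}
For every $\delta$ we can write $F = F_1 + F_2$ so that
\begin{equation}\label{Fsplit}
|\dot a(t)| + \|w(t)\|_\infty + \|F_1(t)\|_* \leq \delta\omega(t) + C_\delta E_0\re^{-t}, \qquad |F_2| \lesssim \omega^3\mathbf 1_{\{r \geq 1/\omega\}} + E_0\re^{-t}.
\end{equation}
\end{lemma}

\begin{proof}
The function $m = |u|^2 - f_a^2$ satisfies
\[
(\partial_t - \Delta + 2)m = 2m\big(2(1-f_a^2) - m\big) - 2\big(|\nabla u|^2 - |\nabla V_a|^2\big) + \dot a\cdot\nabla f_a^2.
\]
By~\eqref{basic} and (V1), the right-hand side is $O(\omega(1+r)^{-1} + \omega^2)$. The kernel of $\partial_t - \Delta + 2$ decays exponentially in space and time, and $|\dot a| \leq 1$. So Duhamel's formula gives
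\[
|m| + |\nabla m| \lesssim \omega(1+r)^{-1} + \omega^2 + E_0\re^{-t}.
\]
For $r \geq 1$ we have $F = \rho^{-2}(b_a + \nabla\gamma)\cdot(\nabla f_a^2 + \nabla m)$ and $b\cdot\nabla f = 0$. This proves~\eqref{Fbound} there, and for $r \leq 1$ it follows from~\eqref{basic}.

On $\{r \leq R\}$ we have $|F| + |w| \lesssim \mathcal C_R$. On $\{r > R\}$ we have $|w| \lesssim |m|$. There we use~\eqref{Fbound} to split $F$ into a part of size $O(\omega r^{-2})$, whose $\|\cdot\|_*$-norm is $O(\omega R^{-2/3})$, and a part $F_2$ as in~\eqref{Fsplit}. Choosing $R$ large and then applying Proposition~\ref{p:core} proves~\eqref{Fsplit}.
\end{proof}

\subsection{The force balance}\label{sec:force}

For the rest of this section, $\mu = 0$. We set
\[
\ell = \frac1\eta, \qquad \lambda = \frac14\int_0^\infty\frac{\re^{-\tau/\ell^2}}{1+\tau}\de\tau = \frac12\log\ell + O(1).
\]
We extend $a$ by $a(t) = a(0)$ for $t < 0$, and define the averaged position and velocity
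\[
\tilde a(t) = \frac1{4\lambda}\int_0^\infty\frac{\re^{-\tau/\ell^2}}{1+\tau}\,a(t-\tau)\de\tau, \qquad v = \partial_t\tilde a.
\]
The averaging weight is a probability density with mean at most $\ell^2/(4\lambda)$. So~\eqref{basic} and~\eqref{Fsplit} give, for every $\delta$,
\begin{equation}\label{lag}
|v| \leq \sup|\dot a|, \qquad |a - \tilde a| \lesssim \ell/\lambda, \qquad |a - \tilde a| \leq \delta\ell/\lambda + C_\delta E_0.
\end{equation}
With $F_{\mathrm{out}} = (1 - \chi^\ell_a)F$, the ambient current $K$ and the induced field $P$ are the bounded solutions of
\begin{align}
(\partial_t - \Delta)K &= -2\pi\varphi^\ell_av^\perp + \nabla F_{\mathrm{out}}, & K(0) &= \nabla\gamma(0),\label{defK}\\
(\partial_t - \Delta + \ell^{-2})P &= \pi\varphi_a\dot a^\perp, & P(0) &= 0.\label{defP}
\end{align}

We write $X \approx Y$ if $|X - Y| \leq \delta\eta + C_\delta E_0(1+t)^{-1/2}$ for every $\delta$. In particular, $X \approx 0$ if $|X| \lesssim \eta/\lambda$. Call a kernel $\mathcal K \geq 0$ \emph{admissible} if $\int\mathcal K$ and $\sup_\tau\sqrt\tau\,\mathcal K(\tau)$ are bounded by constants independent of $\eta$, $x$ and $t$. By~\eqref{Fsplit}, admissible kernels satisfy
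\begin{equation}\label{rule}
\int_0^t\mathcal K(\tau)|\dot a(t-\tau)|\de\tau \approx 0.
\end{equation}

\begin{proposition}\label{p:balance}
We have $\nabla\gamma \approx K - P$ and $|K| \lesssim \eta\lambda$ on $\R^2 \times [0,T]$. On $\{r \leq 1\}$ we have
\begin{equation}\label{balance}
K \approx P \approx \lambda v^\perp.
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{phase} and~\eqref{defK}, we have $\nabla\gamma - K + P = X_1 - 2\pi X_2 + X_3$, where
\[
X_1 = \Ht\big[\nabla(\dot a\cdot b_a) + 2\pi\varphi^\ell_a\dot a^\perp\big] + P, \qquad X_2 = \Ht\big[\varphi^\ell_a(\dot a - v)^\perp\big], \qquad X_3 = \Ht\big[\nabla(\chi^\ell_aF)\big].
\]
Estimates~\eqref{K3} and~\eqref{Fsplit} give $X_3 \approx 0$, since $\chi_a^\ell$ vanishes for $r \geq \ell$.

For $X_2$, put $\Xi = \varphi^\ell_a(a - \tilde a)^\perp$ and $\mathcal G_1 = \nabla\Xi + \dot a\otimes\Xi$. Then $\Xi(0) = 0$ and
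\begin{equation}\label{Xi}
\varphi^\ell_a(\dot a - v)^\perp = (\partial_t - \Delta)\Xi + \dv\mathcal G_1.
\end{equation}
Both $\Xi$ and $\mathcal G_1$ are supported in $\{r \leq \ell\}$. By~\eqref{lag}, $|\Xi| \lesssim \eta/\lambda$ and $|\mathcal G_1| \lesssim \eta^2/\lambda$. Hence
\[
|X_2| \lesssim \frac\eta\lambda + \frac{\eta^2}\lambda\int_0^\infty\min\{\tau^{-1/2},\ell^2\tau^{-3/2}\}\de\tau \lesssim \frac\eta\lambda.
\]

We write $X_1$ as an integral over $\tau = t - s \in [0,t]$, with all kernels evaluated at $z(\tau) = x - a(t-\tau)$. Fix $\Lambda \geq 1$. For $\tau \leq \Lambda\ell^2$, the first identity in~\eqref{ident} gives the integrand
\[
(\re^{\tau\Delta}\Sigma)\dot a + \big(\pi(\re^{-\tau/\ell^2} - 1)\re^{\tau\Delta}\varphi + 2\pi\re^{\tau\Delta}\varphi^\ell\big)\dot a^\perp.
\]
The coefficient of $\dot a^\perp$ is $O(\ell^{-2})$. By~\eqref{K1} and~\eqref{K4} with $T_* = \Lambda\ell^2$, both coefficients are bounded on this range by admissible kernels, with constants depending on $\Lambda$. So this part is $\approx 0$ by~\eqref{rule}. For $\tau \geq \Lambda\ell^2$, the second identity in~\eqref{ident} gives the integrand
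\[
\frac{\mathrm d}{\mathrm d\tau}\big[\re^{\tau\Delta}b(z(\tau))\big] - \Delta\re^{\tau\Delta}b - \big(2\pi\re^{\tau\Delta}(\varphi - \varphi^\ell) - \pi\re^{-\tau/\ell^2}\re^{\tau\Delta}\varphi\big)\dot a^\perp.
\]
By~\eqref{K1}, \eqref{K2} and $|\dot a| \lesssim \eta$, its integral is $O(\eta/\sqrt\Lambda)$. As $\Lambda$ is arbitrary, $X_1 \approx 0$. This proves $\nabla\gamma \approx K - P$. Since $|P| \lesssim \eta\lambda$ by~\eqref{defP}, it follows that $|K| \lesssim \eta\lambda$.

Now let $r \leq 1$, so that $|z(\tau)| \lesssim 1 + \eta\tau$. By~\eqref{K2} and the definition of $v$,
\[
|P - \lambda v^\perp| \lesssim \int_0^t\re^{-\tau/\ell^2}\frac{1+\eta\tau}{(1+\tau)^{3/2}}|\dot a(t-\tau)|\de\tau,
\]
and this kernel is admissible. Finally, $\nabla\gamma \approx 0$ on $\{r \leq 1\}$ by Proposition~\ref{p:core}, so $K \approx P$ there.
\end{proof}

\subsection{A differential inequality for the ambient current}

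The parabolic distance to the past trajectory and to the initial time is measured by
\[
D_0(x,t) = \inf_{s \leq t}\big(|x - a(s)| + \sqrt{t-s}\big), \qquad D = \min\{D_0,\sqrt{1+t}\}.
\]
Let $r \geq \ell/2$. Since $|\dot a| \lesssim \eta$, for each $s \leq t$ we have either $|x - a(s)| \geq r/2$ or $t - s \gtrsim r\ell$. Hence
\begin{equation}\label{D0}
D_0 \gtrsim \sqrt{r\ell} \gtrsim \ell.
\end{equation}
Put $h = 1 - \rho^2 - |k|^2$. We claim that
\begin{equation}\label{far}
|\nabla^j\rho| + |\nabla^jk| \lesssim \eta D^{-j}, \qquad |\nabla^jh| \lesssim \eta D^{-2-j}, \qquad j = 1,2,\quad r \geq \ell/2.
\end{equation}
For $D \leq 4$ this follows from~\eqref{basic}. For $D > 4$, the backward cylinder of radius $D/4$ at $(x,t)$ lies in $\{t \geq 0\}$, and on it the distance to the vortex is at least $D_0/2 \gtrsim \ell$. So $|\rho - 1| + |k| \lesssim \eta$ on this cylinder, and~\eqref{far} follows from Lemma~\ref{l:interior}.

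We first show that $K$ is nearly constant on the support of its source.

\begin{lemma}\label{l:osc}
For $r \leq \ell$ we have $|K(x,t) - K(a(t),t)| \lesssim E_0 + \eta^2 + \sup|\dot a|$. If $T \geq \ell$, then $\|K(\ell) - \re^{\ell\Delta}\nabla\gamma(0)\|_\infty \lesssim \eta^2$.
\end{lemma}

\begin{proof}
We use the Duhamel formula for~\eqref{defK}. The initial term is $O(E_0)$. Next,
\[
\ell\,\big\|\nabla\Ht[\varphi^\ell_av^\perp]\big\|_\infty \lesssim \ell\sup|v|\int_0^\infty(\ell^2+\tau)^{-3/2}\de\tau \lesssim \sup|\dot a|,
\]
and at $t = \ell$ we have $\Ht[\varphi^\ell_av^\perp] = O(\eta^2)$. By~\eqref{D0} and~\eqref{far}, we can write $F_{\mathrm{out}} = F' + F''$ with
\[
|F'| \lesssim \eta^2\ell^{-1/2}(r+\ell)^{-1/2}, \qquad |F''| \lesssim \eta^2(1+t)^{-1/2}.
\]
Then $\Ht[\nabla F''] = O(\eta^2)$, and the part of $\Ht[\nabla F']$ with $\tau = t - s \leq \ell^2$ is also $O(\eta^2)$. The remaining part has oscillation on $B_\ell(a(t))$ at most a constant times
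\[
\ell\int_{\ell^2}^\infty\sup_s\|\nabla^2\re^{\tau\Delta}F'(s)\|_\infty\de\tau \lesssim \eta^2\ell^{1/2}\int_{\ell^2}^\infty\tau^{-5/4}\de\tau \lesssim \eta^2.\qedhere
\]
\end{proof}

We introduce the operator
\[
\mathcal D = \partial_t - A:\nabla^2, \qquad A = I - 2\rho^{-2}k\otimes k\,\mathbf 1_{\{r \geq 2\ell\}}.
\]
It satisfies $A \leq I$ and $|A - I| \lesssim \eta^2$. The discontinuity of $A$ is harmless, as we only apply $\mathcal D$ pointwise to classical functions.

\begin{proposition}\label{p:ineq}
If $\eta$ is sufficiently small, there is a function $W(x,t)$, of class $C^2$ in $x$ and $C^1$ in $t$, such that $|W| \leq \eta^{9/4}$ and, for every constant vector $k_*$ with $|k_*| \leq \eta$,
\begin{equation}\label{ineq}
\mathcal D\Big(\tfrac12|K - k_*|^2 - W\Big) \leq \varphi^\ell_a\Big(\eta^{5/2} - 2\pi(K - k_*)\cdot v^\perp\Big) \qquad \text{on } \R^2 \times (0,T].
\end{equation}
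\end{proposition}

\begin{proof}
Put
\[
\varrho = \ell + |x - a(s)| + \sqrt{t-s}, \qquad I_j(x,t) = \int_{-\infty}^t\varrho^{-j}\de s.
\]
We have $I_3 \lesssim \eta$, so $I_4^2 \leq I_3I_5 \lesssim \eta I_5$. For $r \leq 2\ell$, the times $t - s \leq \ell^2$ show that $I_5 \gtrsim \ell^{-3}$. For $r \geq \ell/2$, pick $s_0$ at which the infimum $D_0$ is nearly attained. Then $\varrho \lesssim D_0$ for $s \in [s_0 - D_0,s_0]$, and therefore
\begin{equation}\label{D4}
D^{-4} \lesssim I_5 + (1+t)^{-2}.
\end{equation}

\noindent\textbf{The difference $N = k - K$.} By~\eqref{ident}, \eqref{phase} and~\eqref{defK},
\[
(\partial_t - \Delta)N = -2\pi(\varphi - \varphi^\ell)_a\dot a^\perp - 2\pi\varphi^\ell_a(\dot a - v)^\perp - \Delta b_a + \nabla(\chi^\ell_aF), \qquad N(0) = b(\cdot - a(0)).
\]
The function $2\pi(\varphi - \varphi^\ell)$ is the curl of $b - \ell^{-1}b(\cdot/\ell)$, which is supported in $\{|x| \leq \ell\}$ and has $L^1$-norm $O(\ell)$. Moreover, $\Delta b = 2\pi\nabla^\perp\varphi$ and $\re^{t\Delta}b = -\int_{-\infty}^0\re^{(t-s)\Delta}\Delta b\de s$. By~\eqref{Fbound}, $\|\chi^\ell_aF\|_{L^1} \lesssim 1$. Together with~\eqref{Xi}, this gives
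\[
N + 2\pi\Xi = \int_{-\infty}^t\re^{(t-s)\Delta}\dv\mathcal G(s)\de s,
\]
where $\mathcal G(s)$ is supported in $\{|y - a(s)| \leq \ell\}$ and $\|\mathcal G(s)\|_{L^1} \lesssim 1$.

Let $r \geq 2\ell$. Since $|\dot a| \lesssim 1/\ell$, every $y$ in the support of $\mathcal G(s)$ satisfies $|x - y| + \sqrt{t-s} \gtrsim \varrho$. The derivatives of order $j+1$ of the heat kernel are $O((|x-y| + \sqrt{t-s})^{-3-j})$, and $\Xi$ vanishes near $x$. Hence
\begin{equation}\label{Nbound}
|\nabla N| \lesssim I_4, \qquad |\nabla^2N| \lesssim I_5, \qquad r \geq 2\ell.
\end{equation}

\noindent\textbf{The equation for $K$.} We claim that
\begin{equation}\label{Kerr}
\big|\mathcal DK + 2\pi\varphi^\ell_av^\perp\big| \lesssim \eta|\nabla K|^2 + \eta I_5 + \eta^{3/2}(1+t)^{-5/4}.
\end{equation}
For $r < \ell/2$ the left-hand side vanishes. For $\ell/2 \leq r < 2\ell$ it equals $|\nabla F_{\mathrm{out}}|$. By~\eqref{D0} and~\eqref{far}, this is at most a constant times
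\[
\eta^2D^{-2} \lesssim \eta^2\ell^{-2} + \eta^2(1+t)^{-1}\mathbf 1_{\{1+t \leq \ell^2\}} \lesssim \eta I_5 + \eta^{3/2}(1+t)^{-5/4}.
\]
For $r \geq 2\ell$ we use $\rho^2 = 1 - |k|^2 - h$ to write
\[
F = -\rho^{-2}\big(2k\otimes k:\nabla k + k\cdot\nabla h\big).
\]
Here $k$ is locally a gradient and $|\nabla\rho| \lesssim \eta|\nabla k| + |\nabla h|$. Differentiating and using~\eqref{far}, we obtain
\[
\big|\nabla F - (A - I):\nabla^2k\big| \lesssim \eta|\nabla k|^2 + \eta|\nabla^2h| + |\nabla k||\nabla h| + \eta|\nabla h|^2 \lesssim \eta|\nabla k|^2 + \eta^2D^{-4}.
\]
Inserting $k = K + N$ and applying~\eqref{D4} and~\eqref{Nbound} proves~\eqref{Kerr}.

Since $|K - k_*| \lesssim \eta\lambda$, the term $\eta|\nabla K|^2$ in~\eqref{Kerr} is absorbed by the term $-A_{ij}\partial_iK\cdot\partial_jK$ that arises when $\mathcal D$ is applied to $\frac12|K - k_*|^2$. Thus
\begin{equation}\label{Ysub}
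\mathcal D\tfrac12|K - k_*|^2 \leq -2\pi\varphi^\ell_a(K - k_*)\cdot v^\perp + C\eta^2\lambda I_5 + C\eta^{5/2}\lambda(1+t)^{-5/4}.
\end{equation}

\noindent\textbf{The barrier.} Consider
\[
\Gamma(z,\tau) = \tau(|z|^2+\tau)^{-5/2} - C_1\tau^{-3/2}\re^{-|z|^2/4\tau}.
\]
A direct computation gives
\[
(\partial_\tau - \Delta)\Gamma = (|z|^2+\tau)^{-5/2}\Big(1 + O\Big(\frac\tau{|z|^2+\tau}\Big)\Big) + \frac{C_1}2\tau^{-5/2}\re^{-|z|^2/4\tau}.
\]
We fix $C_1$ so large that this is at least $\frac12(|z|^2+\tau)^{-5/2}$. We also have $|\nabla^2\Gamma| \lesssim (|z|^2+\tau)^{-5/2}$ and $|\Gamma| \lesssim \tau^{-3/2}$. Finally, there is $C_2 \geq 1$ such that $\Gamma \geq 0$ for $|z| \geq C_2\sqrt\tau$. With $\tau_0 = \ell^2/(2C_2)^2$, set
\[
W_0(x,t) = \int_{-\infty}^t\Gamma\big(x - a(s),t - s + \tau_0\big)\de s.
\]
Then $|W_0| \lesssim \eta$. Since $|A - I| \lesssim \eta^2$, there is $c > 0$ such that
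\[
\mathcal DW_0 \geq cI_5 + \Gamma(x - a(t),\tau_0) \geq cI_5 - C\ell^{-3}\mathbf 1_{\{r \leq \ell/2\}} \geq cI_5 - C'\eta\varphi^\ell_a.
\]
For a large constant $C_3$, let
\[
W = C_3\eta^2\lambda W_0 + C_3\eta^{5/2}\lambda\int_0^t(1+s)^{-5/4}\de s.
\]
Then $\mathcal DW$ dominates the last two terms in~\eqref{Ysub}, up to an error $O(\eta^3\lambda)\varphi^\ell_a$, and $|W| \lesssim \eta^{5/2}\lambda$. This proves the proposition for small $\eta$.
\end{proof}

\section{Nonlinear stability analysis}\label{sec:proofs}

We keep the translated time variable. We use the weak maximum principle for bounded functions $\Theta$ on $\R^2 \times [t_1,t_2]$ in the following form: if $\Theta(t_1) \leq \Theta_*$ and $\mathcal D\Theta \leq 0$ wherever $\Theta > \Theta_*$, then $\Theta \leq \Theta_*$. It follows by considering a maximum of $\Theta - \varepsilon(|x|^2 + 5t)$ and letting $\varepsilon \to 0$.

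\begin{proof}[Proof of Theorem~\ref{t:main}]
\textbf{Approach.} We will show that~\eqref{boot} with $\mu = 0$ implies the key inequality
\begin{equation}\label{key}
\dist(u(t)) \leq (\delta\eta + C_\delta E_0)(2+t)^{-\mu}, \qquad -1 \leq t \leq T,
\end{equation}
for every $\delta$. Let us first explain how this closes the argument, for either value of $\mu$. By Proposition~\ref{p:local}(i), there is $C_* \geq 1$ such that a small bound $\dist(u(t)) \leq \nu(2+t)^{-\mu}$ on $[-1,T-1]$ extends to $[-1,T]$ with $C_*\nu$ in place of $\nu$. Choose $\delta = 1/(2C_*)$, $M_0 = \max\{1,2C_\delta\}$ and $\eta = C_*M_0E_0$, and let $E_0$ be so small that $\eta \leq \eta_\delta$. If $\dist(u(t)) \leq M_0E_0(2+t)^{-\mu}$ on $[-1,T-1]$, then~\eqref{boot} holds, and~\eqref{key} gives the same bound on $[-1,T]$. By induction, \eqref{boot} holds for all $T$.

On $[-1,0]$, inequality~\eqref{key} follows from Proposition~\ref{p:local}(i). In view of~\eqref{Fsplit}, it remains to bound $\nabla\gamma$ on $[0,T]$.
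\medskip

\noindent\textbf{Bound on $K$.} Fix $\delta > 0$. By~\eqref{balance}, \eqref{Fsplit} and Lemma~\ref{l:osc}, there is $C_\delta$ such that, for small $\eta$, the number $\kappa = \delta\eta + C_\delta E_0$ satisfies
\[
|K(0)| \leq \kappa, \qquad |K - \lambda v^\perp| \leq \kappa \quad \text{on } \{r \leq \ell\}.
\]
At a point with $r \leq \ell$ and $|K| \geq 2\kappa$, we therefore have
\[
2\pi K\cdot v^\perp \geq \frac{2\pi}\lambda|K|\big(|K| - \kappa\big) \geq \frac{4\pi\delta^2\eta^2}\lambda \geq \eta^{5/2},
\]
provided $\eta$ is small. By~\eqref{ineq} with $k_* = 0$, the function $\Theta = \frac12|K|^2 - W$ satisfies $\mathcal D\Theta \leq 0$ wherever $\Theta > \Theta_* := 2\kappa^2 + \eta^{9/4}$. Also $\Theta(0) \leq \Theta_*$. The maximum principle yields $\Theta \leq \Theta_*$, and hence
\begin{equation}\label{Kbound}
|K| \leq 3\kappa \qquad \text{on } \R^2 \times [0,T].
\end{equation}

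\noindent\textbf{Bounds on $P$ and $\nabla\gamma$.} We enlarge $C_\delta$ if necessary. By~\eqref{balance} and~\eqref{Kbound}, we have $|P| \lesssim \kappa$ on $\{r \leq 1\}$. Outside this set the source in~\eqref{defP} vanishes, and $P(0) = 0$. So the maximum principle gives $|P| \lesssim \kappa$ everywhere. By Proposition~\ref{p:balance}, $|\nabla\gamma| \lesssim \kappa$. Since $\delta$ is arbitrary, this proves~\eqref{key}.
\medskip

\noindent\textbf{Conclusion.} Now~\eqref{boot} holds for all $T$ with $\eta = C_*M_0E_0$. The statements on the zero follow from Proposition~\ref{p:local}, and~\eqref{e:main1} follows from~\eqref{basic}. By~\eqref{Kbound} and~\eqref{balance}, with a fixed $\delta$,
\begin{equation}\label{Kv}
|K| \lesssim \eta, \qquad |v| \lesssim \eta/\lambda.
\end{equation}
Together with~\eqref{lag}, this gives~\eqref{e:main2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mobility}]
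The previous proof uses $E_0$ only as an upper bound, so we may take $E_0 = 3|k_0|$. Then~\eqref{boot} and~\eqref{Kv} hold for all $T$, with $\eta$ a fixed multiple of $|k_0|$. In this proof, $o(1)$ denotes quantities that tend to zero as $\epsilon \to 0$, uniformly in $x$, $t$ and the data. By~\eqref{balance},
\begin{equation}\label{mob1}
\lambda v^\perp(t) = K(a(t),t) + o(\eta), \qquad t \geq \ell.
\end{equation}
We will show that $K = k_0 + o(\eta)$ for all $t \geq \ell$.
\medskip

\noindent\textbf{Initial estimate.} By Proposition~\ref{p:local}(ii), $\|\gamma(0) - \gamma_0\|_\infty \lesssim \eta$. Hence Lemma~\ref{l:osc} gives
\[
\|K(\ell) - k_0\|_\infty \leq \epsilon|k_0| + C\eta\ell^{-1/2} + C\eta^2 = o(\eta).
\]
Let $[\ell,T_1)$ be the maximal interval on which $\|K(t) - k_0\|_\infty < |k_0|/2$. By~\eqref{mob1}, the component of $\tilde a$ in the direction $-k_0^\perp$ increases on this interval with speed $\gtrsim 1/(\ell\lambda)$.
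\medskip

\noindent\textbf{A barrier along the trajectory.} For $\ell \leq t < T_1$ put
\[
Z(x,t) = \int_\ell^t\Gamma_1\big(x - a(s),\ell^2 + t - s\big)\de s, \qquad \Gamma_1(z,\tau) = \tau^{-3/4}\re^{-|z|^2/4\tau}.
\]
Since $A \leq I$ and $\operatorname{tr}A \geq \frac32$, we have
\[
(\partial_\tau - A:\nabla^2)\Gamma_1 = \Big(\frac{2\operatorname{tr}A - 3}{4\tau} + \frac{|z|^2 - Az\cdot z}{4\tau^2}\Big)\Gamma_1 \geq 0.
\]
Therefore $\mathcal DZ \geq \Gamma_1(x - a(t),\ell^2) \gtrsim \ell^{1/2}\varphi^\ell_a$.

To bound $Z$, consider the times with $2^n\ell^2 \leq \ell^2 + t - s < 2^{n+1}\ell^2$. The integral of the Gaussian factor over these times is $O(2^n\ell^2)$. It is also $O(2^{n/2}\ell^2\lambda)$, because $|a - \tilde a| \lesssim \ell$ and $\tilde a$ advances with speed $\gtrsim 1/(\ell\lambda)$. Summing over $n \geq 0$, we find
\[
0 \leq Z \lesssim \ell^{1/2}\sum_{n \geq 0}2^{-3n/4}\min\{2^n,2^{n/2}\lambda\} \lesssim (\ell\lambda)^{1/2}.
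\]

\noindent\textbf{Comparison.} By~\eqref{Kv}, the right-hand side of~\eqref{ineq} with $k_* = k_0$ is $O(\eta^2/\lambda)\varphi^\ell_a$. So, for a large constant $C$, the function
\[
\Theta = \tfrac12|K - k_0|^2 - W - C\eta^2\lambda^{-1}\ell^{-1/2}Z
\]
satisfies $\mathcal D\Theta \leq 0$. The maximum principle gives $|K - k_0|^2 \leq o(\eta^2) + O(\eta^2\lambda^{-1/2}) = o(\eta^2)$ on $[\ell,T_1)$. By continuity, $T_1 = \infty$ if $\epsilon$ is small.

Now~\eqref{mob1} yields $v = -\lambda^{-1}(k_0^\perp + o(\eta))$ for $t \geq \ell$. By~\eqref{lag}, $a - \tilde a = o(\ell/\lambda)$. The displacement during $[0,\ell]$ is $O(1)$, which is also $o(\ell/\lambda)$. Hence, for all $t \geq s \geq 0$,
\[
a(t) - a(s) = -\lambda^{-1}\big(k_0^\perp + o(\eta)\big)(t-s) + o(\ell/\lambda).
\]
Since $\lambda = \frac12\log(1/|k_0|) + O(1)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:decay}]
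Assume~\eqref{boot} with $\mu = \frac12$. We prove~\eqref{key}, and again only $\nabla\gamma$ has to be estimated. Fix $\delta > 0$ and put $\kappa = \delta\eta + C_\delta E_0$, with $C_\delta \geq 1$ as in~\eqref{Fsplit} and in Proposition~\ref{p:core} for $R = 2$. Since $\gamma_0 = 0$, Proposition~\ref{p:local} gives $\|\gamma(0)\|_{C^1} \lesssim E_0$.
\medskip

\noindent\textbf{Bound on $\nabla\gamma$.} Let $P_0 = \pi\Ht[\varphi_a\dot a^\perp]$. By~\eqref{phase} and~\eqref{ident},
\[
\nabla\gamma + P_0 = \nabla\re^{t\Delta}\gamma(0) + \Ht[\Sigma_a\dot a] + \Ht[\nabla F].
\]
The first term is $O(E_0(1+t)^{-1/2})$. The last term is $O(\kappa(1+t)^{-1/2})$ by~\eqref{K3} and~\eqref{Fsplit}. For the middle term, note that~\eqref{basic} implies
\begin{equation}\label{slow}
|a(t) - a(s)| \lesssim \eta(t-s)(1+t)^{-1/2}, \qquad 0 \leq s \leq t.
\end{equation}
We use $|\dot a(s)| \lesssim \kappa(1+s)^{-1/2}$, together with~\eqref{K1} for $s \leq t/2$ and~\eqref{K4} with $T_* = 1+t$ for $s \geq t/2$. This gives
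\[
|\nabla\gamma + P_0| \lesssim \kappa(1+t)^{-1/2}.
\]
By Proposition~\ref{p:core}, it follows that $|P_0| \lesssim \kappa(1+t)^{-1/2}$ on $\{r \leq 1\}$.

To extend this bound to all $x$, put $P_1 = \pi\Ht[(1+s)\varphi_a\dot a^\perp]$, where $s$ is the integration variable. Then
\[
|(1+t)P_0 - P_1| \lesssim \int_0^t\frac{t-s}{1+t-s}|\dot a(s)|\de s \lesssim \kappa\sqrt{1+t}.
\]
Thus $|P_1| \lesssim \kappa\sqrt{1+t}$ on $\{r \leq 1\}$. Outside this set $P_1$ solves the heat equation, and $P_1(0) = 0$. By the maximum principle, the bound on $P_1$ holds everywhere. Hence $|P_0| + |\nabla\gamma| \lesssim \kappa(1+t)^{-1/2}$, which proves~\eqref{key}.

As before, \eqref{boot} now holds for all $T$, with $\eta$ a fixed multiple of $E_0$. So~\eqref{basic} gives the asserted decay estimate.
\medskip

\noindent\textbf{Bound on $\gamma$.} Applying~\eqref{K1}, \eqref{K3} and~\eqref{Fsplit} to the Duhamel formula for~\eqref{phase}, we obtain
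\[
\|\gamma(t)\|_\infty \lesssim E_0 + E_0\int_0^t\Big((1+t-s)^{-1/2}(1+s)^{-1/2} + (1+s)^{-3/2}\Big)\de s \lesssim E_0.
\]
Therefore $\|u - V_a\|_\infty \leq \|\gamma\|_\infty + \|w\|_\infty \lesssim E_0$.
\medskip

\noindent\textbf{Bound on $a$.} We evaluate the bound on $P_0$ at $x = a(t)$. By~\eqref{K2} and~\eqref{slow},
\[
\Big|\int_0^t\frac{\dot a(s)}{1+t-s}\de s\Big| \lesssim \frac{E_0}{\sqrt{1+t}}.
\]
Integrating over $t \in [0,T]$ gives $\big|\int_0^T\log(1+T-s)\dot a(s)\de s\big| \lesssim E_0\sqrt{1+T}$. On the other hand,
\[
\int_0^T\log\Big(\frac{1+T}{1+T-s}\Big)|\dot a(s)|\de s \lesssim E_0\sqrt{1+T}.
\]
Adding the two estimates yields $|a(T) - a(0)|\log(1+T) \lesssim E_0\sqrt{1+T}$. Since $|a(t)| \lesssim E_0$ for $0 \leq t \leq 1$, the proof is complete.
\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

\subsection{Optimality}

Theorem~\ref{t:mobility} shows that the speed in~\eqref{e:main2} has the optimal order. It also shows that the left-hand side of~\eqref{e:main1} cannot tend to zero in general, and that arbitrarily small currents carry the vortex to infinity. The rate $t^{-1/2}$ in Theorem~\ref{t:decay} is the rate for the gradient of a bounded solution of the heat equation. We expect this rate and the bound on $|a(t)|$ to be sharp, but have not proved lower bounds. The constants $\epsilon$ and $M$ are not explicit, because Proposition~\ref{p:core} rests on compactness.

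\subsection{Steady motion}

Theorem~\ref{t:mobility} identifies the mean velocity to leading order. It does not show that the solution converges to a steadily traveling vortex, and it does not determine the constant inside the logarithm that was computed in~\cite{BPK,PIR}. Both would require a finer description of the core than Proposition~\ref{p:liouville} provides.

\subsection{Larger currents and other flows}

The matrix $I - 2(1-|k|^2)^{-1}k\otimes k$, which governs the far field, is positive definite exactly in the Eckhaus range $|k|^2 < \frac13$. Whether a vortex is stable in currents of order one within this range is a question that our perturbative treatment of the core leaves open. For the complex Ginzburg-Landau equation the force acquires a component that is not dissipative, and the sign in~\eqref{ineq} would have to be reexamined.

\appendix

\section{An interior estimate}\label{app:A}

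\begin{lemma}\label{l:interior}
There is $\nu_* > 0$ with the following property. Let $R \geq 1$ and let $u = \rho\re^{\ri\phi}$ be a solution of~\eqref{GL} that is smooth on the closure of $Q_R$. Put $k = \nabla\phi$ and $h = 1 - \rho^2 - |k|^2$, and suppose that $|\rho - 1| + |k| \leq \nu \leq \nu_*$ on $Q_R$. Then, at $(0,0)$,
\[
|\nabla^j\rho| + |\nabla^jk| \lesssim \nu R^{-j}, \qquad |\nabla^jh| \lesssim \nu R^{-2-j}, \qquad j = 1,2.
\]
\end{lemma}

\begin{proof}
We rescale the independent variables to $Q_1$, leaving the values of $\sigma = \rho - 1$, $k$ and $h$ unchanged. By~\eqref{polar},
\[
(\partial_t - \Delta)k = 2\nabla(k\cdot\nabla\log\rho), \qquad (\partial_t - \Delta + 2R^2)\sigma = R^2q, \qquad q = -3\sigma^2 - \sigma^3 - \rho|k|^2.
\]
We use the following Schauder estimate in the spatial variables, cf.~\cite[Chapter~5]{LUN}. If $(\partial_t - \Delta + c)y = q_1 + cq_2$ on $\R^2 \times [-1,0]$ with $y(-1) = 0$ and $c \geq 0$, then
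\[
\sup_t\|y\|_{C^{9/2}} \lesssim \sup_t\|q_1\|_{C^{5/2}} + \sup_t\|q_2\|_{C^{9/2}}.
\]
The constant is independent of $c$. Indeed, on the $n$-th dyadic frequency block, $n \geq 1$, the operator $\re^{\tau(\Delta - c)}$ has norm $O(\re^{-(c + c'4^n)\tau})$ on $L^\infty$, for some $c' > 0$.

For $\frac12 \leq s \leq 1$, let $\Phi(s)$ be the supremum over $t \in [-s^2,0]$ of $\|(\sigma,k)(t)\|_{C^{9/2}(B_s(0))}$. The tame product and composition estimates give, for these $t$,
\[
\|\nabla(k\cdot\nabla\log\rho)\|_{C^{5/2}(B_s(0))} + \|q\|_{C^{9/2}(B_s(0))} \lesssim \nu\Phi(s).
\]
For $s < s' \leq 1$, apply the Schauder estimate to $\zeta k$ and $\zeta\sigma$, where $\zeta$ is a cutoff between $Q_s$ and $Q_{s'}$. The terms containing derivatives of $\zeta$ are of lower order, and we interpolate them between $\Phi(s')$ and $\nu$. For some fixed $n$, we obtain
\[
\Phi(s) \leq \big(C\nu + \tfrac14\big)\Phi(s') + C(s' - s)^{-n}\nu.
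\]
For small $\nu_*$, the standard iteration lemma~\cite[Chapter~V, Lemma~3.1]{GIA} gives $\Phi(\frac34) \lesssim \nu$. This proves the bounds on $\rho$ and $k$.

Next, since $(\partial_t - \Delta)\rho = R^2\rho h$, we have
\[
(\partial_t - \Delta + 2R^2\rho^2)h = 2|\nabla\rho|^2 + 2|\nabla k|^2 - 2k\cdot(\partial_t - \Delta)k.
\]
On $Q_{3/4}$ the right-hand side is $O(\nu)$ in the spatial $C^2$-norm, and $h$ is $O(\nu)$ in the spatial $C^4$-norm. For a cutoff $\zeta$ between $Q_{1/2}$ and $Q_{3/4}$, it follows that
\[
(\partial_t - \Delta + 2R^2)(\zeta h) = 2R^2(1 - \rho^2)\zeta h + O_{C^2}(\nu).
\]
Duhamel's formula gives $\sup_t\|\zeta h\|_{C^2} \leq C\nu\sup_t\|\zeta h\|_{C^2} + C\nu R^{-2}$. We absorb the first term and scale back.
\end{proof}

\section{Local theory}\label{app:B}

\begin{proof}[Proof of Proposition~\ref{p:local}]
We may assume $t_0 = 0$ and $a_0 = 0$. By the maximum principle, $|u| \leq 2$. Fix $y \in \R^2$ and put $z = u - \re^{\ri\gamma_0(y)}V$. Then $|\partial_tz - \Delta z| \lesssim |z|$ and $|z(x,0)| \leq E(1+|x-y|)$. Duhamel's formula and Gr\"onwall's lemma, in the supremum norm with weight $(1+|x-y|)^{-1}$, give
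\[
|z(x,t)| \leq C_SE(1+|x-y|), \qquad 0 \leq t \leq S.
\]
Taking $x = y$ proves (i). Interior parabolic estimates then yield, uniformly in $y$ and for each $n$,
\begin{equation}\label{Cn}
\big\|u - \re^{\ri\gamma_0(y)}V\big\|_{C^n(B_3(y) \times [1/2,S])} \leq C_{S,n}E.
\end{equation}

The matrix $\nabla V(0)$ is invertible, and $|V|$ is bounded below outside any neighborhood of the origin. So, for small $E$, the implicit function theorem shows that $u(t)$ has exactly one zero $a(t)$, which is nondegenerate and smooth in $t$. Moreover, $|a| \leq C_SE$ and
\begin{equation}\label{adot}
\dot a = -(\nabla u)^{-1}\partial_tu\big|_{x = a(t)},
\end{equation}
so that $|\dot a| \leq C_SE$. We may therefore replace $V$ by $V_a$ in~\eqref{Cn}, for derivatives of at most first order in time. On $\{r \geq \frac12\}$ we have $u\overline{V_a} = \re^{\ri\gamma_0}(f_a^2 + O(E))$. Hence $u\overline{V_a}$ has a smooth argument $\tilde\gamma = \gamma_0 + O(E)$ there. By~\eqref{Cn}, $\tilde\gamma - \gamma_0(y)$ and its derivatives are $O(E)$ on $B_3(y) \cap \{r \geq \frac12\}$. Inserting this into~\eqref{coords} proves (ii).

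For (iii), let $\nu$ denote the $C^2$-norm in the statement. We may assume that $\nu$ is small, since otherwise (iii) follows from (ii). By~\eqref{adot}, $|\dot a(t)| \lesssim \nu$. On $\{\frac12 \leq r \leq R\}$ we have $\tilde\gamma - \alpha = \arg(\re^{-\ri\alpha}u\overline{V_a})$ modulo $2\pi$. This function, its spatial derivatives up to second order, $\partial_t\tilde\gamma$ and $\nabla\partial_t\tilde\gamma$ are all $O(\nu)$. Now (iii) follows from~\eqref{coords}.
\end{proof}

\end{document}
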